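\documentclass[twoside,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{manualthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\Mt}{\widetilde{\mathcal M}}
\newcommand{\cP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\CC}{\mathbb C}
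\newcommand{\TT}{\mathbb T}
\newcommand{\CS}{/\!\!/}
\newcommand{\eps}{\varepsilon}
\newcommand{\mon}{\mathsf m}
\newcommand{\slot}{\,\cdot\,}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\III}{\mathrm{III}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\UCP}{UCP}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Structure of the Hypergroup of a Local Discrete Subfactor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bischoff, Del Vecchio and Giorgetti showed that an irreducible local discrete
subfactor $\N\subset\M$ is the fixed point inclusion of a canonical compact
hypergroup $K$, in a weak sense of the word. We show that $K$ satisfies all the
axioms of Dunkl, Jewett and Spector, and we determine its identity component: it
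is always a double coset hypergroup $G\CS H$ of compact groups. If $\M$ is
generated over $\N$ by finitely many charged fields, then $\N\subset\M$ is a finite
depth inclusion followed by a group-subgroup inclusion of compact Lie groups.

In particular, discrete inclusions of conformal nets have no exotic connected
symmetries, and finite index inclusions have finite depth without any rationality
assumption. As an application, the Jones index of a simple object of an arbitrary
unitary braided tensor category is a cyclotomic integer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the operator algebraic approach to quantum field theory, a pair of theories
$\A\subset\B$ is recorded by the subfactors $\A(I)\subset\B(I)$ \cite{LR95}, and one
would like to recover the smaller theory as the invariants of a symmetry of the
larger one. In four dimensions, compact groups and their subgroups are the relevant
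objects \cite{DR90,CDR01}. In chiral conformal field theory the statistics is
braided, and groups no longer suffice. Bischoff \cite{Bi17} proved that a subnet of
finite index is the fixed point net of a finite hypergroup. Bischoff, Del Vecchio
and Giorgetti \cite{BDG21} passed to infinite index. For every irreducible local
discrete type $\III$ subfactor $\N\subset\M$, they showed that the extreme
$\N$-bimodular unital completely positive (ucp) maps on $\M$ form a compact
hypergroup $K=K(\N\subset\M)$ with $\M^K=\N$, and that $K$ is a group if the depth is
two. They later added a Galois correspondence \cite{BDG22} and a version for nets
\cite{BDG23}. For recent work on hypergroup symmetry of chiral algebras, see
\cite{GR26,CGG26}.

This leaves open what kind of object $K$ is. The axioms verified in \cite{BDG21} are
weaker than the standard ones of Dunkl, Jewett and Spector (DJS) \cite{Je75,BH95},
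because they give no control on the supports of convolutions. Moreover, the infinite
hypergroups computed there are products of a double coset hypergroup $G\CS H$ with a
finite hypergroup. The authors ask, after \cite[Rmk.~9.29]{BDG21}, for examples of
another kind, for instance a connected $K$ which has a representation of non-integer
hyperdimension.

In this work we show that the two known sources, compact groups and fusion
categories, are the only building blocks. The reason is a rigidity phenomenon. An
element of $K$ close to the identity almost commutes with the monodromy of the
braiding. Since the monodromy has finite spectrum, it then commutes exactly. This
imitates the proof that a connected group centralizes every finite conjugacy class.
It follows that the braiding becomes a symmetry over the fixed points of the identity
component, where Doplicher--Roberts duality is available. Duality theory has been
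used to classify extensions in \cite{CDR01,Ca04,Xu05}, and \cite{CGG26} contains an
algebraic counterpart. In those works the relevant category is known to be symmetric
at the outset. Here this is the point to be proved.

The paper is organized as follows. Section~\ref{sec:prelim} collects what we use from
\cite{BDG21,BDG22}. Section~\ref{sec:estimate} contains the norm identity behind our
arguments. In Section~\ref{sec:DJS} we deduce:

\begin{manualthm}{\ref{thm:DJS}}
The hypergroup of an irreducible local discrete type $\III$ subfactor is a
DJS-hypergroup.
\end{manualthm}

In the same section we show that the weight of an element of $K$ equals its dimension
as a quantum channel (Theorem~\ref{thm:weight}). This proves the two conjectures made
in \cite[Sec.~9.3]{BDG21}. Section~\ref{sec:identity} contains the main result.

\begin{manualthm}{\ref{thm:structure}}
Let $\N\subset\M$ be an irreducible local discrete type $\III$ subfactor, let $K^0$ be
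the identity component of $K(\N\subset\M)$, and put $\cP=\M^{K^0}$.
\begin{enumerate}
\item $\cP$ is generated by the directed family of all intermediate subfactors $\Q$
with $[\Q:\N]<\infty$.
\item There are a factor $\Mt\supset\M$, a minimal action of a compact metrizable
group $G$ on $\Mt$, and a closed subgroup $H$ with $G/H$ connected, such that
$\cP=\Mt^G$ and $\M=\Mt^H$. In particular $K^0\cong G\CS H$.
\item If $\M$ is generated by $\N$ and finitely many charged fields, then
$[\cP:\N]<\infty$ and $G$ is a Lie group.
\end{enumerate}
\end{manualthm}

Thus the connected examples asked for in \cite{BDG21} do not exist. In
Section~\ref{sec:braided} we treat the finite index layer, by applying the same
methods to Longo--Rehren inclusions.

\begin{manualthm}{\ref{thm:depth}}
A connected commutative Q-system in a unitary braided tensor category generates a
fusion subcategory. In particular, every irreducible local subfactor of finite index
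has finite depth.
\end{manualthm}

\begin{manualthm}{\ref{thm:cyclotomic}}
If $\rho$ is a simple object of a unitary braided tensor category, then $d(\rho)^2$ is
a cyclotomic integer.
\end{manualthm}

The categories may have infinitely many simple objects. For fusion categories the
first statement is vacuous and the second is contained in \cite{ENO05}. Hence, for an
arbitrary conformal net, the index of an irreducible sector or of a subnet is a
cyclotomic integer whenever it is finite. Restrictions on small index values of
subnets were obtained in \cite{CKL10}.

In Section~\ref{sec:discrete} we prove that a minimal action of a compact hypergroup
always gives a discrete subfactor, as conjectured in the footnote to
\cite[Prop.~5.4]{BDG21}. So discreteness cannot be removed from the orbifold theorem.
Finally, Section~\ref{sec:example} gives a conformal inclusion whose hypergroup is not
the product of a double coset hypergroup with a finite one. The two layers in
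Theorem~\ref{thm:structure} therefore need not split. We do not classify the ways in
which they can be glued.

\section{Local discrete subfactors}\label{sec:prelim}

All von Neumann algebras have separable predual. Except in
Section~\ref{sec:discrete}, $\N\subset\M$ is an irreducible local discrete type $\III$
subfactor \cite[Def.~2.1, 2.16]{BDG21}, with inclusion map $\iota$, conditional
expectation $E$, and dual canonical endomorphism $\theta=\bar\iota\iota$. Unitary
tensor categories are rigid, with simple unit, direct sums and subobjects.

\subsection{Charged fields}

We fix a full unitary tensor subcategory $\C\subset\End(\N)$ containing the
irreducible components of $\theta$, with a unitary braiding $\eps$ for which the
subfactor is local. The smallest choice is the category $\langle\theta\rangle_0$
generated by these components. We write $\eps^+_{\rho,\sigma}=\eps_{\rho,\sigma}$,
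$\eps^-_{\rho,\sigma}=\eps_{\sigma,\rho}^*$, and
$\mon_{\rho,\sigma}=\eps_{\sigma,\rho}\eps_{\rho,\sigma}$ for the monodromy. For
$\sigma,\tau\in\C$ put
\[
\Hom(\iota\sigma,\iota\tau)=\{a\in\M: a\sigma(n)=\tau(n)a\text{ for all }n\in\N\},
\qquad H_\tau=\Hom(\iota,\iota\tau).
\]
The following facts are in \cite[Sec.~3]{ILP98} and \cite[Sec.~2]{BDG21}. The space of
\textbf{charged fields} $H_\rho$ is a Hilbert space with inner product $\psi^*\chi$, of
dimension at most $d(\rho)$. One has $H_\rho^*\subset\N H_{\bar\rho}$, and the spaces
$\N H_\rho$ span a weakly dense $*$-subalgebra of $\M$. For an irreducible subfactor
with a normal faithful expectation, this density characterizes discreteness. Locality
means that
\begin{equation}\label{eq:local}
\eps^\pm_{\rho,\sigma}\psi\chi=\chi\psi,\qquad \psi\in H_\rho,\ \chi\in H_\sigma .
\end{equation}
By the conjugate equations, every $a\in\Hom(\iota\sigma,\iota\tau)$ has the form
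\begin{equation}\label{eq:frob}
a=t\psi,\qquad \psi\in H_\kappa,\quad t\in\Hom(\kappa\sigma,\tau),\quad
\kappa=\tau\bar\sigma .
\end{equation}
In particular $\Hom(\iota\sigma,\iota\tau)$ is finite-dimensional. We call
$\N\subset\M$ \textbf{finitely generated} if $\M$ is generated by $\N$ and a single
$H_\sigma$. Taking direct sums, one sees that this is the hypothesis of
Theorem~\ref{thm:structure}(3), and that $\sigma$ can be chosen self-conjugate.

\subsection{The hypergroup}\label{sec:hyp}

Let $\UCP_\N(\M)$ be the set of $\N$-bimodular ucp maps on $\M$, and let $K$ be the set
of its extreme points. These maps are normal and faithful, and they preserve every
$H_\rho$. We recall from \cite[Thm.~4.34, Cor.~4.47, Thm.~4.51]{BDG21} the following.

The space $K$ is compact and metrizable. Each $\phi\in\UCP_\N(\M)$ is the barycenter of
a unique probability measure $\mu_\phi$ on $K$, and $\phi\mapsto\mu_\phi$ is an affine
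homeomorphism onto the probability measures. Composition of maps defines the
convolution, which is jointly weak$^*$ continuous, with unit $e=\id$. There is an
involution $\phi\mapsto\phi^\sharp$, which is the Hilbert space adjoint on each
$H_\rho$. The Haar measure $\mu_K=\mu_E$ has full support. With the notation
$g(x*y)=\int g\dd(\delta_x*\delta_y)$,
\begin{equation}\label{eq:haar}
\delta_x*(g\mu_K)=(T_xg)\mu_K,\quad\text{where }(T_xg)(y)=g(x^\sharp*y),\quad g\in C(K).
\end{equation}
The operators $T_x$ extend to a $*$-representation of the convolution algebra on
$L^2(K,\mu_K)$. For $\psi,\chi\in H_\rho$ put $f_{\psi,\chi}(x)=x(\psi)^*\chi$. These are
the complex conjugates of the trigonometric polynomials of \cite{BDG21}. They form a
dense $*$-subalgebra of $C(K)$, in which sums are given by direct sums and
\begin{equation}\label{eq:mult}
f_{\psi\psi',\chi\chi'}=f_{\psi,\chi}\,f_{\psi',\chi'} .
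\end{equation}

Each $x\in K$ has a minimal dilation $x=v^*\beta(\slot)v$. Here $\beta\in\End(\M)$ is
irreducible, and $v\in\M$ is an isometry with $vn=\beta(n)v$ for $n\in\N$. Conversely,
any such pair $(\beta,v)$ defines a point of $K$ \cite[Lem.~9.9]{BDG21}.

\subsection{$\alpha$-induction}

For $\sigma\in\C$ there are $\alpha^\pm_\sigma\in\End(\M)$ with
\begin{equation}\label{eq:alpha}
\alpha^\pm_\sigma(n)=\sigma(n),\qquad
\alpha^\pm_\sigma(\psi)=\eps^\pm_{\rho,\sigma}\psi\qquad(n\in\N,\ \psi\in H_\rho).
\end{equation}
Namely,
$\alpha^\mp_\sigma=\bar\iota^{-1}\circ\Ad\eps^\pm_{\sigma,\theta}\circ\sigma\circ\bar\iota$,
where the braiding is extended to the direct sum $\theta$. See \cite{LR95,BE98}, and
\cite[Sec.~3]{BDG22} for infinite index; our labels $\pm$ are chosen so that
\eqref{eq:alpha} holds. By \eqref{eq:alpha},
$\alpha^\pm_\sigma\alpha^\pm_\tau=\alpha^\pm_{\sigma\tau}$, and $\alpha^\pm_\sigma$
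commutes with every $\phi\in\UCP_\N(\M)$. For $a\in\Hom(\iota\sigma,\iota\tau)$,
$b\in\M$ and $\kappa\in\C$ we have
\begin{equation}\label{eq:main}
a\,\alpha^\pm_\sigma(b)=\alpha^\pm_\tau(b)\,a,\qquad
\alpha^\pm_\kappa(a)=\eps^\pm_{\tau,\kappa}\,a\,(\eps^\pm_{\sigma,\kappa})^* .
\end{equation}
Indeed, by \eqref{eq:frob} we may assume that $a$ is a morphism of $\C$ or a charged
field, and we may take $b$ to be a charged field. Then \eqref{eq:main} follows from
naturality, the hexagon identities and \eqref{eq:local}. In particular
$\Hom(\alpha^\pm_\sigma,\alpha^\pm_\tau)=\Hom(\iota\sigma,\iota\tau)$.

\section{A norm identity}\label{sec:estimate}

In this section $x=v^*\beta(\slot)v$ is a point of $K$, written in its minimal dilation.
The first lemma says that a corner of the tube algebra of \cite{PSV18} acts on $v$
through a character.

\begin{lem}\label{lem:cluster}
For $\psi,\chi\in H_\rho$ we have $\beta(\psi^*)v\chi=f_{\psi,\chi}(x)\,v$. Consequently
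\begin{equation}\label{eq:cluster}
x(a\psi^*)\chi=f_{\psi,\chi}(x)\,x(a),\qquad a\in\M .
\end{equation}
\end{lem}

\begin{proof}
Put $w=\beta(\psi^*)v\chi-f_{\psi,\chi}(x)v$, so that $wn=\beta(n)w$ for $n\in\N$. For
$\psi',\chi'\in H_\sigma$, equation \eqref{eq:mult} gives $v^*\beta(\psi'^*)w\chi'=0$.
Since $v^*\beta(\psi'^*)w$ belongs to $H_\sigma^*$, it vanishes. Hence
$w^*\beta(\N H_\sigma)v=0$ for all $\sigma$. By density $w^*\beta(\M)v=0$, and $w=0$ by
minimality.
\end{proof}

\begin{defi}
Let $\kappa,\sigma\in\C$. An \textbf{$x$-vector of type $(\kappa,\sigma)$} is a finite
sum of elements $\beta(a)vb$ with $b\in\Hom(\iota\kappa,\iota\tau)$,
$a\in\Hom(\iota\tau,\iota\sigma)$ and $\tau\in\C$. For an isometry $\psi\in H_\rho$ put
\[
\eta_\psi(x)=\bigl(2-2\re f_{\psi,\psi}(x)\bigr)^{1/2}.
\]
\end{defi}

The function $\eta_\psi$ is continuous on $K$. It vanishes at $x$ exactly when
$x(\psi)=\psi$. The point of the next lemma is that the error term is proportional to
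$\xi$, and that this holds for both signs.

\begin{lem}\label{lem:identity}
Let $\xi$ be an $x$-vector of type $(\kappa,\sigma)$ and $\psi,\chi\in H_\rho$. Then
\begin{equation}\label{eq:eigen}
\beta(\alpha^\pm_\sigma(\psi))^*\,\xi\,\alpha^\pm_\kappa(\chi)=f_{\psi,\chi}(x)\,\xi .
\end{equation}
If $\psi$ is an isometry, then
$\Delta^\pm=\beta(\alpha^\pm_\sigma(\psi))\xi-\xi\alpha^\pm_\kappa(\psi)$ satisfies
\begin{equation}\label{eq:norm}
(\Delta^\pm)^*\Delta^\pm=\eta_\psi(x)^2\,\xi^*\xi .
\end{equation}
\end{lem}

\begin{proof}
We omit the sign. For $\xi=\beta(a)vb$, by \eqref{eq:main} and \eqref{eq:alpha}, the left
side of \eqref{eq:eigen} is
\[
\beta(a)\,\beta(\alpha_\tau(\psi))^*\,v\,\alpha_\tau(\chi)\,b
=\beta(a)\,\beta(\psi^*\eps_{\rho,\tau}^*)\,v\,\eps_{\rho,\tau}\chi\,b
=\beta(a)\,\beta(\psi^*)v\chi\,b .
\]
Now use Lemma~\ref{lem:cluster} and linearity. Next,
$\xi^*\xi\in\Hom(\iota\kappa,\iota\kappa)$ commutes with $\alpha_\kappa(\M)$. So the two
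diagonal terms in $\Delta^*\Delta$ are both equal to $\xi^*\xi$, and the cross terms are
given by \eqref{eq:eigen}.
\end{proof}

\section{The axioms of Dunkl, Jewett and Spector}\label{sec:DJS}

\subsection{Supports of convolutions}

For closed $X,Y\subset K$, let $X*Y$ be the closure of the union of the sets
$\supp(\delta_x*\delta_y)$ with $x\in X$, $y\in Y$. Continuity of the convolution gives
$\supp(\mu*\nu)=\supp\mu*\supp\nu$ for probability measures. Hence this operation is
associative. We write $x*y$ for $\{x\}*\{y\}$.

\begin{prop}\label{prop:support}
If $x,y\in K$, $z\in x*y$, and $\psi,\chi\in H_\rho$ are isometries, then
\[
|f_{\psi,\chi}(z)-f_{\psi,\chi}(x)|\le\eta_\psi(y).
\]
\end{prop}

\begin{proof}
Let $(\beta_1,v_1)$ and $(\beta_2,v_2)$ be the minimal dilations of $x$ and $y$. Put
$\beta=\beta_1\beta_2$, $\nu=\delta_x*\delta_y$ and $f=f_{\psi,\chi}$. Take
$\psi',\chi'\in H_\tau$ and set
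\[
g=f_{\psi',\chi'},\qquad \xi=\beta_2(\psi'^*)v_2,\qquad w=\beta_1(\xi)v_1\chi' .
\]
Integrating \eqref{eq:cluster} against $\nu$ and using \eqref{eq:mult}, we get
\[
w^*\beta(\psi^*)w\chi=\chi'^*(x\circ y)\bigl(\psi'(\psi'\psi)^*\bigr)\chi'\chi
=\int f|g|^2\dd\nu,
\]
and in the same way $w^*w=\int|g|^2\dd\nu$.

Put $w'=\beta_1(\xi\alpha^+_\tau(\psi))v_1\chi'$. Since $\xi$ is a $y$-vector of type
$(\tau,\id)$, equation \eqref{eq:norm} gives $\|\beta(\psi)w-w'\|=\eta_\psi(y)\|w\|$.
Since $v_1\chi'$ is an $x$-vector of type $(\id,\tau)$ and $\xi^*\xi$ commutes with
$\alpha^+_\tau(\psi)^*$, equation \eqref{eq:eigen} gives
\[
w'^*w\chi=\chi'^*v_1^*\beta_1(\xi^*\xi)\,\beta_1(\alpha^+_\tau(\psi))^*(v_1\chi')\chi
=f(x)\,w^*w .
\]
Therefore
\[
\Bigl|\int(f-f(x))\,|g|^2\dd\nu\Bigr|\le\eta_\psi(y)\int|g|^2\dd\nu .
\]
By density this holds for all $g\in C(K)$. Now let $g$ concentrate at $z$.
\end{proof}

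\begin{thm}\label{thm:DJS}
The hypergroup of an irreducible local discrete type $\III$ subfactor is a
DJS-hypergroup.
\end{thm}

\begin{proof}
Two of the axioms in \cite[Sec.~1.1.2]{BH95} are not covered by
Section~\ref{sec:hyp}. Axiom (HG7) says that $e\in x^\sharp*y$ if and only if $x=y$.
Axiom (HG4) says that $(x,y)\mapsto x*y$ is continuous in the Michael topology, which
here is the topology of the Hausdorff distance.

Fix a metric on $K$ invariant under $\sharp$, and write $B(x,\delta)$ for closed balls.
Let $\delta>0$. By compactness, finitely many functions $f_{\psi,\chi}$ uniformly
separate all pairs of points at distance at least $\delta$. So
Proposition~\ref{prop:support} and the involution give a closed neighbourhood
$U=U^\sharp\subset B(e,\delta)$ of $e$ with
\begin{equation}\label{eq:U}
x*U\subset B(x,\delta),\qquad U*x\subset B(x,\delta)\qquad\text{for all }x\in K .
\end{equation}
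Choose a continuous $g\ge0$ supported in $U$ with $g(e)>0$. By \eqref{eq:haar} and the
full support of $\mu_K$,
\begin{equation}\label{eq:pos}
\{y:(T_xg)(y)>0\}\subset x*U .
\end{equation}

If $e\in x^\sharp*y$, then $(T_xg)(y)>0$, so $y\in B(x,\delta)$. As $\delta$ is arbitrary,
$y=x$. For the converse, note that
\[
0<\|T_xg\|_2^2=\int\langle g,T_zg\rangle\dd(\delta_{x^\sharp}*\delta_x)(z).
\]
So there is $z\in x^\sharp*x$ for which $z*U$ meets $U$, and then $z\in B(e,2\delta)$.
As $x^\sharp*x$ is closed, it contains $e$. This proves (HG7).

In particular $(T_xg)(x)>0$. By \eqref{eq:pos} and the involution,
\begin{equation}\label{eq:open}
x*U\text{ and }U*x\text{ are neighbourhoods of }x .
\end{equation}
For $x'\in U*x$ and $y'\in y*U$ we have $x'*y'\subset U*(x*y)*U$, and by \eqref{eq:U} the
latter set lies within distance $2\delta$ of $x*y$. Thus $x*y$ is upper semicontinuous
in $(x,y)$. It is lower semicontinuous because $\delta_x*\delta_y$ is weak$^*$
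continuous. This proves (HG4).
\end{proof}

\subsection{Subhypergroups}

A closed subhypergroup is a closed set $L\ni e$ with $L^\sharp=L$ and $L*L\subset L$. By
Theorem~\ref{thm:DJS}, it has a normalized Haar measure $\mu_L$, and the measures on
the double coset hypergroup $K\CS L$ are the $L$-bi-invariant measures on $K$
\cite{Je75,BH95}. The barycenter $E_L$ of $\mu_L$ is a normal faithful conditional
expectation onto $\M^L$.

We use the Galois correspondence of \cite[Sec.~4, 5]{BDG22}: the map $L\mapsto\M^L$ is
an order reversing bijection onto the intermediate von Neumann algebras, both
$\N\subset\M^L$ and $\M^L\subset\M$ are irreducible local discrete type $\III$
subfactors, and $K(\M^L\subset\M)=L$.

\begin{lem}\label{lem:sub}
\begin{enumerate}
\item If $a\in\M$ is fixed by a neighbourhood of $e$, then it is fixed by an open
subhypergroup.
\item $K(\N\subset\M^L)\cong K\CS L$. Moreover, $L$ is open if and only if
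$[\M^L:\N]<\infty$.
\item The connected component $K^0$ of $e$ is the intersection of the open
subhypergroups.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:open}, a closed subhypergroup which contains a neighbourhood of $e$ is
open.

(1) Let $\Omega$ be a cyclic and separating vector for $\M$ inducing an $E$-invariant
state. The operators $V_x\colon b\Omega\mapsto x(b)\Omega$ are contractions and
$V_{x^\sharp}=V_x^*$. A vector fixed by a contraction is fixed by its adjoint. By strict
convexity, a vector fixed by an average of contractions is fixed by almost all of them.
Hence the stabilizer of $a$ is a closed subhypergroup.

(2) The map $\phi\mapsto\phi\circ E_L$ identifies $\UCP_\N(\M^L)$ with the
$L$-bi-invariant probability measures on $K$. This gives the first claim. If the index
is finite, this convex set is finite-dimensional, so $K\CS L$ is finite and $L$ is
open. If $L$ is open, then $\mu_K\ge\mu_K(L)\mu_L$. So $E(a)\ge\mu_K(L)a$ for positive
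$a\in\M^L$, and the index is finite by the Pimsner--Popa characterization \cite{PP86}.

(3) Open subhypergroups are closed, so they contain $K^0$. Conversely, $K^0$ is the
intersection of the clopen sets $C\ni e$. For such a $C$, the set
$\{x: C*x\subset C,\ C*x^\sharp\subset C\}$ is a closed subhypergroup contained in $C$.
By \eqref{eq:U} it contains a neighbourhood of $e$.
\end{proof}

\subsection{Weights and quantum channels}

Let $x=v^*\beta(\slot)v\in K$. Its \textbf{dimension} is $d(\beta)\in[1,\infty]$
\cite{Lo18}, and its \textbf{weight} is $(\delta_{x^\sharp}*\delta_x)(\{e\})^{-1}$. If
$d(\beta)<\infty$, let $r,\bar r$ be a standard solution of the conjugate equations for
$\beta$, and put $b_x=r^*\bar\beta(vv^*)r$. This is a positive number
\cite[Prop.~9.12]{BDG21}. The present subsection is not used later.

\begin{lem}\label{lem:trace}
For all probability measures $\mu,\nu$ on $K$ we have
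$(\mu*\nu)(\{e\})=(\nu*\mu)(\{e\})$.
\end{lem}

\begin{proof}
Fix an isometry $\psi\in H_\rho$ and $s>0$. For $\phi\in\UCP_\N(\M)$ put
\[
F(\phi)=\sum_{n\ge0}\frac{s^n}{n!}\Tr\bigl(\phi|_{H_{\rho^n}}\bigr).
\]
The series converges uniformly. So $F(\phi)=\int F\dd\mu_\phi$, and
$F(\phi\circ\phi')=F(\phi'\circ\phi)$. We claim that
\begin{equation}\label{eq:F}
|F(x)|\le\exp\bigl(-s\,\eta_\psi(x)^2/2\bigr)\,F(e),\qquad x\in K .
\end{equation}

Write $\alpha=\alpha^+_\rho$ and $q=\psi\psi^*$. For a word $w=(w_1,\dots,w_n)$ in the
letters $q$ and $1-q$, put $p_w=w_1\alpha(w_2)\cdots\alpha^{n-1}(w_n)$. By
\eqref{eq:main} the factors commute. Hence the $p_w$ act on $H_{\rho^n}$, by left
multiplication, as orthogonal projections with sum $1$. Suppose that $w_i=q$, and let
$w'$ be $w$ with this letter deleted. Left multiplication by
$J=\alpha^{i-1}(\psi)=\eps_{\rho,\rho^{i-1}}\psi$ is an isometry
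$H_{\rho^{n-1}}\to H_{\rho^n}$, and $p_w=Jp_{w'}J^*$ by \eqref{eq:main}. By bimodularity
and \eqref{eq:mult}, $J^*xJ=\lambda x$ on $H_{\rho^{n-1}}$, where $\lambda=\psi^*x(\psi)$.
Thus $\Tr(p_wx)=\lambda\Tr(p_{w'}x)$.

Let $a_m(x)=\Tr(p_wx)$ for the word $w$ consisting of $m$ letters $1-q$. Then
$|a_m(x)|\le a_m(e)$, and we have shown that
\[
\Tr(x|_{H_{\rho^n}})=\sum_k\binom nk\lambda^ka_{n-k}(x),\qquad\text{so}\qquad
F(x)=\exp(s\lambda)\sum_m\frac{s^m}{m!}a_m(x).
\]
This proves \eqref{eq:F}.

Now let $\psi_1,\psi_2,\dots$ be isometric charged fields which generate $\M$ over $\N$.
Apply the above with $s=k^2$ and with $\psi$ equal to $k^{-1/2}$ times the direct sum of
$\psi_1,\dots,\psi_k$, so that $\eta_\psi^2=k^{-1}\sum_{i\le k}\eta_{\psi_i}^2$. The
resulting functions $F/F(e)$ are bounded by $1$ and converge pointwise to the indicator
function of $\{e\}$. The lemma follows by dominated convergence.
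\end{proof}

\begin{thm}\label{thm:weight}
The weight of every $x\in K$ equals its dimension. If they are finite, then $b_x=1$.
\end{thm}

\begin{proof}
If the weight is finite, then by Lemma~\ref{lem:trace} both $x^\sharp\circ x$ and
$x\circ x^\sharp$ dominate a positive multiple of $\id$. By \cite[Lem.~9.10]{BDG21} this
implies $d(\beta)<\infty$.

Assume now that $d=d(\beta)<\infty$. Put $v'=b_x^{-1/2}\bar\beta(v^*)r$ and
$x'=v'^*\bar\beta(\slot)v'\in K$. Suppose that $\phi=u^*\beta_0(\slot)u$ belongs to
$\UCP_\N(\M)$, with $\beta_0\in\End(\M)$, and let $p$ be the projection onto the
$\id$-isotypic part of $\beta_0$. The Radon--Nikodym theorem for completely positive
maps \cite{Pa73} shows that $u^*pu$ is the largest $c$ for which $\phi-c\,\id$ is
completely positive. That is, $\mu_\phi(\{e\})=u^*pu$.

For $x'\circ x$ we take $\beta_0=\bar\beta\beta$, $u=\bar\beta(v)v'$ and $p=rr^*/d$, and
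we find $r^*u=b_x^{1/2}$. For $x\circ x'$ we take $\beta_0=\beta\bar\beta$,
$u=\beta(v')v$ and $p=\bar r\bar r^*/d$, and we find
$\bar r^*u=b_x^{-1/2}v^*\bar r^*\beta(r)v=b_x^{-1/2}$. So the two atoms at $e$ have
masses $b_x/d$ and $1/(b_xd)$. By Lemma~\ref{lem:trace}, $b_x=1$. By (HG7),
$x'=x^\sharp$, so the weight is $d$.
\end{proof}

\section{The identity component}\label{sec:identity}

\subsection{Rigidity of the monodromy}

For $\rho,\sigma\in\C$ and an isometry $\psi\in H_\rho$, put
\[
W_\sigma(\psi)=\psi^*\mon_{\rho,\sigma}\psi
=\alpha^-_\sigma(\psi)^*\alpha^+_\sigma(\psi)\in\Hom(\iota\sigma,\iota\sigma).
\]

\begin{prop}\label{prop:W}
$W_\sigma(\psi)$ is fixed by an open subhypergroup of $K$.
\end{prop}

\begin{proof}
By \eqref{eq:main}, $W=W_\sigma(\psi)$ is central in the finite-dimensional
$C^*$-algebra $\Hom(\iota\sigma,\iota\sigma)$. Let $W=\sum_\lambda\lambda p_\lambda$ be its
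spectral decomposition. Let $x=v^*\beta(\slot)v\in K$. For two eigenvalues
$\lambda,\lambda'$, consider the $x$-vector $\xi=\beta(p_\lambda)vp_{\lambda'}$ of type
$(\sigma,\sigma)$. Put $X^\pm=\beta(\alpha^\pm_\sigma(\psi))\xi$ and
$Y^\pm=\xi\alpha^\pm_\sigma(\psi)$. Then
\[
(X^-)^*X^+=\xi^*\beta(W)\xi=\lambda\,\xi^*\xi,\qquad
(Y^-)^*Y^+=\xi^*\xi\,W=\lambda'\,\xi^*\xi .
\]
By \eqref{eq:norm}, $\|X^\pm-Y^\pm\|=\eta_\psi(x)\|\xi\|$. Hence
\[
|\lambda-\lambda'|\,\|\xi\|^2\le2\eta_\psi(x)\|\xi\|^2 .
\]
Suppose that $2\eta_\psi(x)$ is smaller than all distances between distinct eigenvalues.
Then $\xi=0$ whenever $\lambda\ne\lambda'$. So $\beta(W)v=vW$ and $x(W)=W$. Apply
Lemma~\ref{lem:sub}(1).
\end{proof}

\subsection{The braiding over an intermediate subfactor}

Let $\Q=\M^L$ for a closed subhypergroup $L$. The maps $\alpha^\pm_\sigma$ commute with
$L$, so they preserve $\Q$. We need an explicit braiding for $\Q\subset\M$. It is the
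relative braiding of B\"ockenhauer and Evans \cite{BE99}, and we include the
verification.

Call $\lambda\in\End(\Q)$ \textbf{ambichiral} if there are $\sigma\in\C$ and an isometry
$u\in\Q$ such that
\[
\alpha^+_\sigma(q)u=u\lambda(q)=\alpha^-_\sigma(q)u,\qquad q\in\Q .
\]
Such a $\lambda$ has finite dimension. If $\lambda'$ is ambichiral through $(\tau,u')$,
then $\lambda\lambda'$ is ambichiral through $\sigma\tau$ and $u\otimes u':=u\lambda(u')$.
Direct sums and subobjects are also ambichiral.

\begin{lem}\label{lem:relative}
The formula
$\eps^\Q_{\lambda,\lambda'}=(u'\otimes u)^*\eps_{\sigma,\tau}(u\otimes u')$ defines a
unitary braiding on the full subcategory of ambichiral endomorphisms. If
$\chi,\chi'\in\M$ are charged fields over $\Q$ for $\lambda,\lambda'$, then
$\eps^\Q_{\lambda,\lambda'}\chi\chi'=\chi'\chi$.
\end{lem}

\begin{proof}
For $a\in\Hom(\iota\sigma,\iota\sigma_1)$ and $b\in\Hom(\iota\tau,\iota\tau_1)$, the second
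formula in \eqref{eq:main}, used once with each sign, gives
\[
\eps_{\sigma_1,\tau_1}\,a\,\alpha^-_\sigma(b)=\alpha^+_{\tau_1}(a)\,b\,\eps_{\sigma,\tau}.
\]
Let $\lambda_1,\lambda_1'$ be ambichiral through $(\sigma_1,u_1)$ and $(\tau_1,u_1')$, and
let $t\in\Hom(\lambda,\lambda_1)$, $t'\in\Hom(\lambda',\lambda_1')$. With $a=u_1tu^*$ and
$b=u_1't'u'^*$ we obtain
\[
\eps_{\sigma_1,\tau_1}(u_1\otimes u_1')(t\otimes t')(u\otimes u')^*
=(u_1'\otimes u_1)(t'\otimes t)(u'\otimes u)^*\eps_{\sigma,\tau}.
\]
In particular $\eps_{\sigma,\tau}$ carries the range of $u\otimes u'$ onto the range of
$u'\otimes u$, so $\eps^\Q$ is unitary. The general case of the identity shows that
$\eps^\Q$ is natural and independent of the choices. The hexagon identities are
compressions of those for $\eps$. Finally, $u\chi\in H_\sigma$, $u'\chi'\in H_\tau$ and
$u\chi u'\chi'=(u\otimes u')\chi\chi'$. So the last claim follows from \eqref{eq:local}.
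\end{proof}

\begin{prop}\label{prop:symmetric}
Let $\cF\subset\C$ be a family closed under conjugation, such that $\N$ and the
$H_\sigma$ with $\sigma\in\cF$ generate $\M$. Suppose that for all $\rho,\sigma\in\cF$
the algebra $\Q$ contains $W_\sigma(\psi)$ for $\psi$ in an orthonormal basis of
$H_\rho$. Then $\Q\subset\M$ is local with respect to a symmetric braiding on
$\langle\theta_{\Q\subset\M}\rangle_0$. If $\N\subset\M$ is finitely generated, so is
$\Q\subset\M$.
\end{prop}

\begin{proof}
Let $\sigma\in\C$ with $H_\sigma\ne0$. The left annihilator of $H_\sigma$ in $\Q$ is
$\Q(1-e_\sigma)$ for a projection $e_\sigma\in\Q$. It is stable under right
multiplication by $\sigma(\N)$, so $e_\sigma\in\Hom(\iota\sigma,\iota\sigma)$. For
$q\in\Q$ and $\psi\in H_\sigma$ we have $\alpha^\pm_\sigma(q)\psi=\psi q$. Hence
$\alpha^+_\sigma(q)e_\sigma=\alpha^-_\sigma(q)e_\sigma$. Choose an isometry
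$u_\sigma\in\Q$ with range projection $e_\sigma$. Then
$\lambda_\sigma=u_\sigma^*\alpha^\pm_\sigma(\slot)u_\sigma|_\Q$ is ambichiral. Every
$\psi\in H_\sigma$ equals $u_\sigma\chi$, where $\chi=u_\sigma^*\psi$ is a charged field
over $\Q$ for $\lambda_\sigma$. This proves the last assertion.

It also shows that the spaces $\Q\chi_1\cdots\chi_n$, with
$\chi_i\in u_{\sigma_i}^*H_{\sigma_i}$ and $\sigma_i\in\cF$, span a weakly dense subspace
of $\M$. Let $\lambda$ be an irreducible component of $\theta_{\Q\subset\M}$, and let
$\chi\ne0$ be a charged field for it. Then $E_L(\chi(\chi_1\cdots\chi_n)^*)\ne0$ for some
such product, and this element lies in
$\Hom(\lambda_{\sigma_1}\cdots\lambda_{\sigma_n},\lambda)$. Thus every object of
$\langle\theta_{\Q\subset\M}\rangle_0$ is contained in a sum of products of the
$\lambda_\sigma$, $\sigma\in\cF$. By Lemma~\ref{lem:relative}, $\Q\subset\M$ is local for
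$\eps^\Q$. By naturality and the hexagon identities, it remains to show that
$\lambda_\rho$ and $\lambda_\sigma$ have trivial monodromy for $\rho,\sigma\in\cF$.

Let $\psi$ belong to the given basis of $H_\rho$. By \eqref{eq:local},
$W_\sigma(\psi)\chi=\chi$ for all $\chi\in H_\sigma$. Since $W_\sigma(\psi)\in\Q$, it
follows that $W_\sigma(\psi)e_\sigma=e_\sigma$. Thus
$(\psi e_\sigma)^*\mon_{\rho,\sigma}(\psi e_\sigma)=(\psi e_\sigma)^*(\psi e_\sigma)$. As
$\mon_{\rho,\sigma}$ is unitary, we get
\[
0=(\mon_{\rho,\sigma}-1)\psi e_\sigma=(\mon_{\rho,\sigma}-1)\alpha^+_\rho(e_\sigma)\psi .
\]
So the element $(\mon_{\rho,\sigma}-1)\alpha^+_\rho(e_\sigma)$ of $\Q$ annihilates
$H_\rho$, and therefore $(\mon_{\rho,\sigma}-1)\alpha^+_\rho(e_\sigma)e_\rho=0$. Now
$\alpha^+_\rho(e_\sigma)e_\rho$ is the range projection of $u_\rho\otimes u_\sigma$. Hence
the monodromy of $\lambda_\rho$ and $\lambda_\sigma$, which is
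$(u_\rho\otimes u_\sigma)^*\mon_{\rho,\sigma}(u_\rho\otimes u_\sigma)$, equals $1$.
\end{proof}

\subsection{The symmetric case}

We use the crossed product of Doplicher and Roberts \cite{DR89a,DR89b}. The von Neumann
algebraic form below is obtained by weak closure in the representation given by a normal
faithful state on $\M$ composed with the group average, as in \cite{DR90}.

\begin{thm}[Doplicher--Roberts]\label{thm:DR}
Let $\M$ be a type $\III$ factor and $\D\subset\End(\M)$ a full unitary tensor
subcategory with countably many irreducible sectors. Suppose that $\D$ has a unitary
symmetry $\eps$ for which all statistics phases are $1$. Then there are a von Neumann
algebra $\Mt\supset\M$, a faithful continuous action of a compact metrizable group $H$ on
$\Mt$ with $\Mt^H=\M$, and finite-dimensional Hilbert spaces of isometries
$V_\lambda\subset\Mt$, $\lambda\in\D$, with the following properties.
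\begin{itemize}
\item Each orthonormal basis $\{\psi_i\}$ of $V_\lambda$ satisfies
$\sum_i\psi_i\psi_i^*=1$, and $\psi a=\lambda(a)\psi$ for $\psi\in V_\lambda$, $a\in\M$.
\item $V_{\id}=\CC1$, the products $V_\lambda V_{\lambda'}$ span $V_{\lambda\lambda'}$, and
$\Hom(\lambda,\lambda')V_\lambda\subset V_{\lambda'}$.
\item $\eps_{\lambda,\lambda'}\psi\psi'=\psi'\psi$ for $\psi\in V_\lambda$,
$\psi'\in V_{\lambda'}$.
\item The spaces $\M V_\lambda$ span a weakly dense $*$-subalgebra of $\Mt$.
\end{itemize}
\end{thm}

\begin{prop}\label{prop:group}
Suppose that the braiding on $\C=\langle\theta\rangle_0$ is a symmetry. Then $\N=\Mt^G$
and $\M=\Mt^H$ for a faithful minimal action of a compact metrizable group $G$ on a type
$\III$ factor $\Mt$ and a closed subgroup $H$. Moreover $K\cong G\CS H$. If $\N\subset\M$
is finitely generated, then $G$ is a Lie group.
\end{prop}

\begin{proof}
We have $\alpha^+_\sigma=\alpha^-_\sigma=:\alpha_\sigma$. Let $\D$ be the full subcategory
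of $\End(\M)$ formed by the subobjects of the $\alpha_\sigma$. It is a unitary tensor
category, and Lemma~\ref{lem:relative} with $\Q=\M$ gives a symmetry on $\D$ extending
$\eps$. The components of $\theta$ have statistics phase $1$ \cite[Cor.~2.20]{BDG21},
hence so do all irreducible objects of $\C$. An object of a symmetric unitary tensor
category has only phases $1$ exactly when the antisymmetrizer vanishes on its high
tensor powers \cite{DHR71}. This condition passes from $\sigma$ to $\alpha_\sigma$ and its
subobjects. So Theorem~\ref{thm:DR} applies to $\D$. Let $F\colon\Mt\to\M$ be the average
over $H$.

We claim that $\N'\cap\Mt=\CC1$. Let $z\in\N'\cap\Mt$. Then $F(z)$ is a scalar, and we may
assume that $F(z)=0$. Let $\lambda\in\D$ be irreducible, $u\in\Hom(\lambda,\alpha_\sigma)$
an isometry, and $\psi\in V_\lambda$. Then
$uF(\psi z)\in H_\sigma=\Hom(\id,\alpha_\sigma)$, so $F(\psi z)\in\Hom(\id,\lambda)$. Thus
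$F(\psi z)=0$ for $\lambda\not\cong\id$, and the same holds for $\lambda\cong\id$ because
$F(z)=0$. By density $F(\Mt z)=0$, so $z=0$.

By the claim and the relation $\sum_i\psi_i\psi_i^*=1$, the space $V_{\alpha_\sigma}$
consists of all charged fields of $\N\subset\Mt$ for $\sigma$. In particular it contains
$H_\sigma$. Hence $\N$ and the $V_{\alpha_\sigma}$ generate $\M$, and then also $\Mt$. So
$\N\subset\Mt$ is an irreducible discrete type $\III$ subfactor, with expectation
$E\circ F$, and it is local for $\eps$.

Let $x\in K(\N\subset\Mt)$ and $\psi\in V_{\alpha_\sigma}$. We argue as for
\cite[Thm.~7.5]{BDG21}. Multiplying \eqref{eq:cluster} on the right by $\chi^*$, and
summing over an orthonormal basis, gives $x(a\psi^*)=x(a)x(\psi)^*$ for all $a\in\Mt$.
Hence $x$ is multiplicative. As it preserves the invariant state, $x^\sharp\circ x=\id$.
The same applies to $x^\sharp$. Thus $G=K(\N\subset\Mt)$ is the compact group of all
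automorphisms of $\Mt$ fixing $\N$. It contains $H$ as a closed subgroup, and
$\Mt^G=\N$ by \cite[Thm.~5.7]{BDG21}. By \cite[Prop.~9.7]{BDG21}, $K\cong G\CS H$.

If $\N\subset\M$ is finitely generated, then $\C$ is generated by one object $\sigma$. Then
$\N$ and $V_{\alpha_\sigma}$ generate $\Mt$. So $G$ acts faithfully on the
finite-dimensional space $V_{\alpha_\sigma}$.
\end{proof}

\subsection{The structure theorem}

\begin{thm}\label{thm:structure}
Let $\N\subset\M$ be an irreducible local discrete type $\III$ subfactor, let $K^0$ be the
identity component of $K(\N\subset\M)$, and put $\cP=\M^{K^0}$.
\begin{enumerate}
\item $\cP$ is generated by the directed family of all intermediate subfactors $\Q$ with
$[\Q:\N]<\infty$.
\item There are a factor $\Mt\supset\M$, a minimal action of a compact metrizable group
$G$ on $\Mt$, and a closed subgroup $H$ with $G/H$ connected, such that $\cP=\Mt^G$ and
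$\M=\Mt^H$. In particular $K^0\cong G\CS H$.
\item If $\M$ is generated by $\N$ and finitely many charged fields, then
$[\cP:\N]<\infty$ and $G$ is a Lie group.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Lemma~\ref{lem:sub}, the subfactors $\Q$ in question are the $\M^L$ with $L$ open.
These $L$ are closed under finite intersections, and their intersection is $K^0$. So
$K^0$ is a closed subhypergroup, and (1) follows from the Galois correspondence.

(2) By Proposition~\ref{prop:W}, all the operators $W_\sigma(\psi)$ lie in $\cP$. Apply
Proposition~\ref{prop:symmetric} with $\Q=\cP$ and $\cF=\C$, and then
Proposition~\ref{prop:group} to $\cP\subset\M$. This gives $\Mt$, $G$ and $H$, with
$K^0=K(\cP\subset\M)\cong G\CS H$. If $G/H$ were disconnected, $H$ would lie in a proper
open subgroup of $G$. The image of this subgroup would be a proper clopen subset of the
connected space $G\CS H$, which is impossible.

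(3) Let $\sigma$ be self-conjugate and such that $\N$ and $H_\sigma$ generate $\M$. By
Proposition~\ref{prop:W}, some open subhypergroup $L$ fixes the finitely many operators
$W_\sigma(\psi)$, with $\psi$ in an orthonormal basis of $H_\sigma$. By
Proposition~\ref{prop:symmetric} with $\Q=\M^L$ and $\cF=\{\sigma\}$, and by
Proposition~\ref{prop:group}, $L$ is a double coset hypergroup of a compact Lie group. So
it has finitely many components. Hence $K^0$ is open in $L$, and thus in $K$. By
Lemma~\ref{lem:sub}(2), $[\cP:\N]<\infty$. Finally $\cP\subset\M$ is finitely generated,
so $G$ is a Lie group by Proposition~\ref{prop:group}.
\end{proof}

\begin{cor}
If $K(\N\subset\M)$ is connected, then $\N\subset\M$ is a compact group-subgroup subfactor
and $K(\N\subset\M)\cong G\CS H$. In particular, all its hyperdimensions are integers.
\end{cor}

\begin{proof}
In this case $\cP=\N$. For the last statement, see \cite[Rmk.~9.29]{BDG21}.
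\end{proof}

\section{Finite depth and braided tensor categories}\label{sec:braided}

\subsection{Rigidity of commutative Q-systems}

Let $A$ carry a connected commutative Q-system. Its comultiplication can be normalized to
an isometry $c\in\Hom(A,A^2)$, and there is a standard solution
$r=\bar r\in\Hom(\id,A^2)$ of the conjugate equations, such that
\begin{equation}\label{eq:Q}
cc=A(c)c,\qquad cc^*=A(c^*)c,\qquad \eps_{A,A}c=c,
\end{equation}
\begin{equation}\label{eq:Qr}
r^*A(r)=1,\qquad r^*A(c)=c^*,\qquad r^*A(c^*)=r^*c^* .
\end{equation}
The next proposition is a quantitative form of the fact that a commutative separable
algebra has no derivations. For related rigidity results on separable algebra objects,
see \cite{AGP26}.

\begin{prop}\label{prop:rigid}
Let $\sigma,\tau\in\C$. Let $c\in\Hom(\sigma,\sigma^2)$ be an isometry satisfying
\eqref{eq:Q} with $A=\sigma$, and let $c'\in\Hom(\tau,\tau^2)$ be an isometry. If a unitary
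$u\in\Hom(\iota\sigma,\iota\tau)$ satisfies $u\,\alpha^+_\sigma(u)\,c=c'u$, then $u$ is
fixed by an open subhypergroup of $K$.
\end{prop}

\begin{proof}
Let $x=v^*\beta(\slot)v\in K$ and write $\alpha=\alpha^+_\sigma$. On the space of all
$\zeta\in\M$ with $\zeta\sigma(n)=\beta\sigma(n)\zeta$ for $n\in\N$, define the contraction
$\Lambda\zeta=\beta(c^*)\zeta c$. Then $\Lambda v=v$. By \eqref{eq:Q},
\[
(\Lambda\zeta)c^*=\beta(c^*)\,\zeta\,\sigma(c^*)c=\beta(c^*\sigma(c^*))\,\zeta c
=\beta(c^*)\Lambda\zeta .
\]
Multiplying on the right by $c$ gives $\Lambda^2=\Lambda$.

Put $Y=\beta(u^*)vu$ and $\xi=v-Y$. Then $\xi$ is an $x$-vector of type $(\sigma,\sigma)$.
Since $\beta(c'^*)vc'=v$, the hypothesis gives
\[
Y=\beta(c'u)^*\,v\,c'u=\beta(c^*\alpha(u)^*)\,Y\,\alpha(u)c .
\]
By \eqref{eq:main}, $\alpha(u)=\eps_{\tau,\sigma}u\eps_{\sigma,\sigma}^*$. Together with
$\eps_{\sigma,\sigma}^*c=c$, this gives $\beta(c^*\alpha(u)^*)\,v\,\alpha(u)c=\Lambda Y$.
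Subtracting the two equations, and using $\Lambda Y=v-\Lambda\xi$, we find
\begin{equation}\label{eq:der}
\xi=\Lambda\xi+\beta(c^*)\,\beta(\alpha(u))^*\,\xi\,\alpha(u)\,c .
\end{equation}
Write $u=t\psi$ as in \eqref{eq:frob}, with $\psi$ an isometry. Then
$\alpha(u)=\sigma(t)\alpha(\psi)$ and $\xi\sigma(t)=\beta\sigma(t)\xi$. So \eqref{eq:norm}
gives $\|\xi\alpha(u)-\beta(\alpha(u))\xi\|\le\|t\|\,\eta_\psi(x)\|\xi\|$. By
\eqref{eq:der},
\[
\|(1-2\Lambda)\xi\|\le\|t\|\,\eta_\psi(x)\|\xi\| .
\]
As $(1-2\Lambda)^2=1$ and $\|1-2\Lambda\|\le3$, we obtain
$\|\xi\|\le3\|t\|\,\eta_\psi(x)\|\xi\|$. For $x$ near $e$ this forces $\xi=0$. Then
$\beta(u)v=vu$, so $x(u)=u$. Apply Lemma~\ref{lem:sub}(1).
\end{proof}

\subsection{Longo--Rehren inclusions}

Let $\cE$ be a unitary braided tensor category with countably many simple objects up to
isomorphism. By \cite{BHP12}, after tensoring with a type $\III$ factor, we may assume
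that $\cE$ is a full subcategory of $\End(\R)$ for a type $\III$ factor $\R$. Let
$j\colon\R\to\bar\R$ be the antilinear isomorphism onto the conjugate algebra, and put
$\rho^j=j\rho j^{-1}$ and $\N=\R\otimes\bar\R$.

The Longo--Rehren construction \cite{LR95}, extended to infinitely many sectors by Masuda
\cite{Ma00}, gives an irreducible discrete subfactor $\N\subset\M$ with
$\theta=\bigoplus\rho\otimes\rho^j$, where $\rho$ runs over the simple objects. The factor
$\M$ is generated by $\N$ and charged fields $\Psi_\rho\in H_{\rho\otimes\rho^j}$,
$\rho\in\cE$. They satisfy $\Psi_{\id}=1$, $\Psi_\rho^*\Psi_\rho=d(\rho)$ and
\begin{equation}\label{eq:LR}
\Psi_\rho\Psi_\sigma=\Psi_{\rho\sigma},\qquad
(t\otimes1)\Psi_\rho=(1\otimes j(t^*))\Psi_\sigma,\qquad
\Psi_\rho^*=(r^*\otimes j(r^*))\Psi_{\bar\rho},
\end{equation}
for $t\in\Hom(\rho,\sigma)$ and $r\in\Hom(\id,\bar\rho\rho)$ part of a standard solution.
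For simple $\rho$ one has $H_{\rho\otimes\rho^j}=\CC\Psi_\rho$.

Let $\C$ be generated by all $\rho\otimes\sigma^j$, with the braiding $\eps\otimes j(\eps)$.
By \eqref{eq:LR},
$(\eps_{\rho,\sigma}\otimes j(\eps_{\rho,\sigma}))\Psi_{\rho\sigma}=\Psi_{\sigma\rho}$, so
$\N\subset\M$ is local. For an open subhypergroup $L$ of $K(\N\subset\M)$, let $\cE_L$ be
the full subcategory of those $\rho$ with $\Psi_\rho\in\M^L$. By \eqref{eq:LR} it is closed
under sums, products, conjugates and subobjects. Since $[\M^L:\N]<\infty$, it is a fusion
category.

\begin{thm}\label{thm:depth}
A connected commutative Q-system in a unitary braided tensor category generates a fusion
subcategory. In particular, every irreducible local subfactor of finite index has finite
depth.
\end{thm}

\begin{proof}
Let $\cE$ be generated by the Q-system $(A,c,r)$, and write $\eps=\eps_{A,A}$. Put
$\sigma=A\otimes\id$, $\tau=\id\otimes A^j$ and
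\[
u=(r^*\otimes1)\Psi_A\in\Hom(\iota\sigma,\iota\tau).
\]
By \eqref{eq:LR} and \eqref{eq:Qr}, $u^*=(1\otimes j(r^*))\Psi_A$. Moreover
$u^*u=A(r^*)r\otimes1=1$ and $uu^*=1\otimes j(A(r^*)r)=1$. So $u$ is unitary.

By \eqref{eq:alpha}, $\alpha^+_\sigma(u)=(A(r^*)\eps\otimes1)\Psi_A$. Hence
\[
u\,\alpha^+_\sigma(u)\,(c\otimes1)
=\Bigl(r^*A\bigl(A(r^*)\,\eps\,A(c)\bigr)\otimes1\Bigr)\Psi_{A^2}.
\]
Naturality of the braiding gives $A(r^*)\eps A(\eps)=r^*$. Since $\eps c=c$, it follows
that $A(r^*)\eps A(c)=r^*A(c)=c^*$. By \eqref{eq:Qr} and \eqref{eq:LR},
\[
u\,\alpha^+_\sigma(u)\,(c\otimes1)=(r^*c^*\otimes1)\Psi_{A^2}=(1\otimes j(c))\,u .
\]
By Proposition~\ref{prop:rigid}, $u\in\M^L$ for some open $L$. Then
$\Psi_A=u(r\otimes1)\in\M^L$, so $A$ belongs to the fusion category $\cE_L$.

For the second statement, apply this to the Q-system of the subfactor, which is
commutative by locality.
\end{proof}

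Combining this with Theorem~\ref{thm:structure}, we obtain:

\begin{cor}
A finitely generated irreducible local discrete type $\III$ subfactor factors as
$\N\subset\cP\subset\M$, where $\N\subset\cP$ has finite index and finite depth, and
$\cP\subset\M$ is of the form $\Mt^G\subset\Mt^H$ for a compact Lie group $G$.
\end{cor}

\begin{thm}\label{thm:cyclotomic}
If $\rho$ is a simple object of a unitary braided tensor category, then $d(\rho)^2$ is a
cyclotomic integer.
\end{thm}

\begin{proof}
Let $\cE$ be generated by $\rho$. Its Longo--Rehren inclusion is finitely generated. By
Theorem~\ref{thm:structure}, $L=K^0$ is open and isomorphic to some $G\CS H$. For
$\sigma\in\cE$ put $h_\sigma(x)=\Psi_\sigma^*x(\Psi_\sigma)$. By \eqref{eq:mult} and
\eqref{eq:LR}, $\sigma\mapsto h_\sigma$ is additive and multiplicative, and
$h_{\bar\sigma}=\overline{h_\sigma}$.

For simple $\sigma$, the projection $E_L$ acts on the line $\CC\Psi_\sigma$. So
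$\int h_\sigma\dd\mu_L$ equals $d(\sigma)$ if $\sigma\in\cE_L$, and $0$ otherwise. Thus
$\int|h_\rho|^2\dd\mu_L=d(Z)$, where $Z$ is the largest subobject of $\rho\bar\rho$ lying in
$\cE_L$. On the other hand, $h_\rho/d(\rho)$ is a one-dimensional representation of
$L\cong G\CS H$. Its hyperdimension $n$ is an integer \cite[Rmk.~9.29]{BDG21}, and by
definition $\int|h_\rho/d(\rho)|^2\dd\mu_L=1/n$. Hence
\[
d(\rho)^2=n\,d(Z).
\]
Finally, $d(Z)$ is the Frobenius--Perron dimension of an object of a fusion category. It
is a cyclotomic integer by \cite[Cor.~8.54]{ENO05}.
\end{proof}

\section{A remark on discreteness}\label{sec:discrete}

In this section no braiding is assumed. Compact hypergroups and their actions are
understood as in \cite[Def.~3.2, 5.1]{BDG21}.

\begin{thm}
Let a compact hypergroup $K$ act minimally on a type $\III$ factor $\M$, and suppose that
$\N=\M^K$ is of type $\III$. Then $\N\subset\M$ is discrete.
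\end{thm}

\begin{proof}
Let $\Omega$ be the standard vector of the action. The average $E$ over $\mu_K$ is the
conditional expectation onto $\N$ \cite[Prop.~5.3]{BDG21}. Let $e_\N$ be its Jones
projection, $\M_1$ the basic construction, and $\hat E$ the dual operator-valued weight.
We must show that $\hat E$ is semifinite on $\N'\cap\M_1$.

Let $g\ge0$ be continuous on $K$ with integral $1$, and let $\phi$ be the average of the
action over $g\mu_K$. The contraction $V\colon a\Omega\mapsto\phi(a)\Omega$ commutes with
$\N$ and with the modular conjugation, so $V\in\N'\cap\M_1$. Write $E=w^*\gamma(\slot)w$,
with $\gamma$ the canonical endomorphism. Since $\|g\|_\infty E-\phi$ is completely
positive, we have $\phi=w^*T\gamma(\slot)w$ for a positive $T\in\gamma(\M)'\cap\M$
\cite{Pa73}.

Let $\{M_i\}\subset\M$ be a Pimsner--Popa basis, so that $\sum_iM_i^*e_\N M_i=1$
\cite[Prop.~2.4]{BDG21}. From $Vae_\N=\phi(a)e_\N$ we get
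$VV^*=\sum_i\phi(M_i^*)e_\N\phi(M_i)$. The $\gamma(M_i^*)w$ are partial isometries with
orthogonal ranges. Hence
\[
\hat E(VV^*)=\sum_i\phi(M_i^*)\phi(M_i)
=w^*T\Bigl(\sum_i\gamma(M_i^*)ww^*\gamma(M_i)\Bigr)Tw\le\|T\|^2 .
\]
As the support of $g$ shrinks to $e$, the operators $V^*$ converge weakly to $1$. So the
left ideal $\{a\in\N'\cap\M_1:\hat E(a^*a)<\infty\}$ is weakly dense.
\end{proof}

\section{An example}\label{sec:example}

We finish with a hypergroup that is not a product, which settles the remaining case of the
question in \cite{BDG21}.

\begin{example}
Consider the conformal inclusion
\[
\A=L\mathrm{SU}(2)_1^{\,\TT}\otimes L\mathrm{SU}(2)_{10}\ \subset\
\B=L\mathrm{SU}(2)_1\otimes L\mathrm{Spin}(5)_1 ,
\]
where $\TT\subset\mathrm{SO}(3)$ is a circle. By \cite[Sec.~9.4, 9.5]{BDG21} its hypergroup
is $K_1=\TT\times\{e,k\}$, where
$\delta_k*\delta_k=w^{-1}\delta_e+(1-w^{-1})\delta_k$ and $w=2+\sqrt3$. Let $s$ be the flip
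of $\B\otimes\B$. Fix an interval $I$ and put
\[
\N=(\A\otimes\A)^s(I)\ \subset\ \M=(\B\otimes\B)^s(I)\ \subset\
\widehat\M=(\B\otimes\B)(I).
\]
The net $(\A\otimes\A)^s$ contains the Virasoro net of $\B\otimes\B$ and has index $2$ in
$\A\otimes\A$. So $\N\subset\widehat\M$ is irreducible, and it is local and discrete by
\cite[Prop.~9.20]{BDG21}. Its conditional expectation is $\frac12(\id+s)\circ E_L$ with
$L=K_1\times K_1$. Since the Haar measure has full support,
$K(\N\subset\widehat\M)=L\cup sL$. By Lemma~\ref{lem:sub}(2),
\[
K=K(\N\subset\M)=(L\cup sL)\CS\{e,s\}
\]
is the space of unordered pairs of points of $K_1$. It has three components: two M\"obius
bands and a torus.

Suppose that $K\cong(G\CS H)\times F$ with $F$ finite. Then $|F|$ divides $3$. If $|F|=3$,
all components are homeomorphic, which is false. If $|F|=1$, all hyperdimensions are
integers. But the character $\chi$ of $K_1$ which is trivial on $\TT$ and has
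$\chi(k)=-1/w$ satisfies $\int|\chi|^2\dd\mu_{K_1}=1/w$. So $\chi\otimes\chi$ descends to a
character of $K$ with hyperdimension $w^2=7+4\sqrt3$. Hence no such decomposition exists.
\end{example}

\begin{thebibliography}{BDG23}

\bibitem[AGP26]{AGP26} T.~A. Azzouz, M.~Ghosh, S.~Palcoux, \emph{Local Ocneanu rigidity
for separable algebra objects}, arXiv:2609.10440.

\bibitem[Bi17]{Bi17} M.~Bischoff, \emph{Generalized orbifold construction for conformal
nets}, Rev. Math. Phys. \textbf{29} (2017), 1750002.

\bibitem[BDG21]{BDG21} M.~Bischoff, S.~Del Vecchio, L.~Giorgetti, \emph{Compact
hypergroups from discrete subfactors}, J. Funct. Anal. \textbf{281} (2021), 109004;
arXiv:2007.12384.

\bibitem[BDG22]{BDG22} M.~Bischoff, S.~Del Vecchio, L.~Giorgetti, \emph{Galois
correspondence and Fourier analysis on local discrete subfactors}, Ann. Henri Poincar\'e
\textbf{23} (2022); arXiv:2107.09345.

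\bibitem[BDG23]{BDG23} M.~Bischoff, S.~Del Vecchio, L.~Giorgetti, \emph{Quantum
operations on conformal nets}, Rev. Math. Phys. \textbf{35} (2023); arXiv:2204.14105.

\bibitem[BH95]{BH95} W.~R. Bloom, H.~Heyer, \emph{Harmonic analysis of probability
measures on hypergroups}, de Gruyter, 1995.

\bibitem[BE98]{BE98} J.~B\"ockenhauer, D.~E. Evans, \emph{Modular invariants, graphs and
$\alpha$-induction for nets of subfactors I}, Comm. Math. Phys. \textbf{197} (1998),
361--386.

\bibitem[BE99]{BE99} J.~B\"ockenhauer, D.~E. Evans, \emph{Modular invariants, graphs and
$\alpha$-induction for nets of subfactors III}, Comm. Math. Phys. \textbf{205} (1999),
183--228.

\bibitem[BHP12]{BHP12} A.~Brothier, M.~Hartglass, D.~Penneys, \emph{Rigid $C^*$-tensor
categories of bimodules over interpolated free group factors}, J. Math. Phys.
\textbf{53} (2012), 123525.

\bibitem[Ca04]{Ca04} S.~Carpi, \emph{On the representation theory of Virasoro nets},
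Comm. Math. Phys. \textbf{244} (2004), 261--284.

\bibitem[CGG26]{CGG26} S.~Carpi, T.~Gaudio, L.~Giorgetti, \emph{Algebra objects in direct
limit completions of compact Lie group duals and the classification of $c=1$ vertex
operator algebras}, arXiv:2609.00347.

\bibitem[CKL10]{CKL10} S.~Carpi, Y.~Kawahigashi, R.~Longo, \emph{On the Jones index
values for conformal subnets}, Lett. Math. Phys. \textbf{92} (2010), 99--108.

\bibitem[CDR01]{CDR01} R.~Conti, S.~Doplicher, J.~E. Roberts, \emph{Superselection theory
for subsystems}, Comm. Math. Phys. \textbf{218} (2001), 263--281.

\bibitem[DHR71]{DHR71} S.~Doplicher, R.~Haag, J.~E. Roberts, \emph{Local observables and
particle statistics I}, Comm. Math. Phys. \textbf{23} (1971), 199--230.

\bibitem[DR89a]{DR89a} S.~Doplicher, J.~E. Roberts, \emph{Endomorphisms of
$C^*$-algebras, cross products and duality for compact groups}, Ann. of Math.
\textbf{130} (1989), 75--119.

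\bibitem[DR89b]{DR89b} S.~Doplicher, J.~E. Roberts, \emph{A new duality theory for
compact groups}, Invent. Math. \textbf{98} (1989), 157--218.

\bibitem[DR90]{DR90} S.~Doplicher, J.~E. Roberts, \emph{Why there is a field algebra with
a compact gauge group describing the superselection structure in particle physics},
Comm. Math. Phys. \textbf{131} (1990), 51--107.

\bibitem[ENO05]{ENO05} P.~Etingof, D.~Nikshych, V.~Ostrik, \emph{On fusion categories},
Ann. of Math. \textbf{162} (2005), 581--642.

\bibitem[GR26]{GR26} T.~Gannon, B.~C. Rayhaun, \emph{Hypergroup symmetry in relative
quantum field theories and chiral algebras}, arXiv:2606.05279.

\bibitem[ILP98]{ILP98} M.~Izumi, R.~Longo, S.~Popa, \emph{A Galois correspondence for
compact groups of automorphisms of von Neumann algebras with a generalization to Kac
algebras}, J. Funct. Anal. \textbf{155} (1998), 25--63.

\bibitem[Je75]{Je75} R.~I. Jewett, \emph{Spaces with an abstract convolution of
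measures}, Adv. Math. \textbf{18} (1975), 1--101.

\bibitem[Lo18]{Lo18} R.~Longo, \emph{On Landauer's principle and bound for infinite
systems}, Comm. Math. Phys. \textbf{363} (2018), 531--560.

\bibitem[LR95]{LR95} R.~Longo, K.-H. Rehren, \emph{Nets of subfactors}, Rev. Math. Phys.
\textbf{7} (1995), 567--597.

\bibitem[Ma00]{Ma00} T.~Masuda, \emph{Generalization of Longo--Rehren construction to
subfactors of infinite depth and amenability of fusion algebras}, J. Funct. Anal.
\textbf{171} (2000), 53--77.

\bibitem[Pa73]{Pa73} W.~L. Paschke, \emph{Inner product modules over $B^*$-algebras},
Trans. Amer. Math. Soc. \textbf{182} (1973), 443--468.

\bibitem[PP86]{PP86} M.~Pimsner, S.~Popa, \emph{Entropy and index for subfactors}, Ann.
Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 57--106.

\bibitem[PSV18]{PSV18} S.~Popa, D.~Shlyakhtenko, S.~Vaes, \emph{Cohomology and
$L^2$-Betti numbers for subfactors and quasi-regular inclusions}, Int. Math. Res. Not.
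(2018), 2241--2331.

\bibitem[Xu05]{Xu05} F.~Xu, \emph{Strong additivity and conformal nets}, Pacific J. Math.
\textbf{221} (2005), 167--199.

\end{thebibliography}

\end{document}
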